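\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\gS}{\mathfrak{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ran}{Ran}

\title[Random potentials beyond the Stein--Tomas exponent]{Random Schr\"odinger operators beyond the Stein--Tomas exponent: wave operators, absolutely continuous spectrum, and failure of completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

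\begin{document}

\begin{abstract}
We study lattice Schr\"odinger operators whose potential is an arbitrary profile in $\ell^p(\Z^d)$ multiplied by independent Gaussian or Bernoulli variables. For $d=2$, Bourgain developed their scattering theory up to the Stein--Tomas exponent $p=3$ and suggested that one could reach $p=4$. We prove that the wave operators exist almost surely for every $p<4$, and that in the Gaussian case the spectrum in the band is purely absolutely continuous away from thresholds. We also prove that asymptotic completeness can fail for every $p>3$. In dimension $d\ge3$ the same results hold, with exponents $2d$ and $d+1$, at energies where the Fermi surface is convex. The proofs apply the Schatten class interpolation of Frank and Sabin along a stochastic flow of dissipative operators.
\end{abstract}

\maketitle

\section*{Introduction}

A basic question in scattering theory is how slowly a potential may decay before waves cease to move freely at large times. For deterministic potentials in Lebesgue spaces, the Stein--Tomas restriction theorem leads to a complete theory for $V\in L^{(d+1)/2}(\R^d)$ \cite{IS}. Random signs allow for slower decay. In this paper we consider, on $\ell^2(\Z^d)$ with $d\ge2$,
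\begin{equation}\label{eq:H}
H=H_0+V,\qquad V(x)=v_x\omega_x .
\end{equation}
Here $H_0$ is the discrete Laplacian, with symbol $e(\xi)=\sum_j(2-2\cos\xi_j)$, and $v\ge0$ is a deterministic profile in $\ell^p(\Z^d)$. The $\omega_x$ are independent, and either all standard Gaussian or all symmetric Bernoulli. We work at energies in
$$J=(0,4)\cup(4d-4,4d).$$
For $d=2$ this is the whole spectrum of $H_0$ except for the three thresholds. One asks for which $p$ the following statements hold almost surely.
\begin{enumerate}
\item[(a)] The wave operators $W_\pm=\text{s-}\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}\one_J(H_0)$ exist.
\item[(b)] The spectrum of $H$ in $J$ is purely absolutely continuous.
\item[(c)] The range of $W_\pm$ is the absolutely continuous subspace of $H$ associated with $J$.
\end{enumerate}

Following work of Rodnianski and Schlag \cite{RS}, Bourgain \cite{B02} obtained absolutely continuous spectrum and complete wave operators for $d=2$ when $v_x\le C\langle x\rangle^{-1/2-\delta}$; see also Denisov \cite{D} for the continuum. In \cite{B03} he used the Stein--Tomas theorem to treat $v\in\langle x\rangle^{-\delta}\ell^3(\Z^2)$. There is a gap between these two results, since $\langle x\rangle^{-1/2-\delta}$ belongs to $\ell^p(\Z^2)$ only for $p$ close to $4$ or larger. Bourgain observed that a Knapp example prevents his estimates from going past $p=3$. He suggested that a renormalization of the self-energy, combined with the Carleson--Sj\"olin--Zygmund restriction theorem, should lead to the exponent $4$. Cuenin and Merz \cite{CM} carried his method to $\R^d$, where it bounds eigenvalues of complex random potentials for $p<d+1$. They discuss the $\ell^4$ problem in their introduction and record that it is open. The recent preprint \cite{OAI} on weak stationary disorder in $d\ge3$ concerns a different regime and does not cover general profiles.

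We show that the answer depends on which property is asked for:
\begin{itemize}
\item \emph{If $p<2d$, then} (a) \emph{holds almost surely. In the Gaussian case so does} (b).
\item \emph{For every $p>d+1$ there is a profile in $\ell^p$ for which} (c) \emph{fails almost surely.}
\end{itemize}
The profile in the first statement need not be small, regular or pointwise decaying at any rate, and the potential is not renormalized. Thus for $d=2$ the existence of wave operators extends to all $p<4$, whereas Bourgain's exponent $3$ is optimal for completeness. We do not treat the endpoint $p=2d$, we do not exclude singular spectrum in the Bernoulli case, and for $d\ge3$ we say nothing about the middle of the band.

Let us explain the difficulty. Averaging the Born series produces the self-energy $-gv^2$, where $g$ is the diagonal entry of $R_0(z)=(H_0-z)^{-1}$, and hence the operator $vR_0(z)v$. In the continuum, Frank and Sabin \cite{FS} proved
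\begin{equation}\label{eq:FS}
\|W_1(-\Delta-z)^{-1}W_2\|_{\gS^{d+1}}\le C\|W_1\|_{L^{d+1}}\|W_2\|_{L^{d+1}},\qquad |z|=1 .
\end{equation}
They place the weights inside an analytic family and interpolate between an operator norm bound and a Hilbert--Schmidt bound. For weights in $L^p$ with $p>d+1$, no such estimate holds, even in operator norm.

We keep their interpolation, but take the operator norm bound from another source. Since $\im g>0$, the self-energy is absorbing. We connect it to $V$ by a path
$$V_t=vM(t)-(1-t)gv^2,\qquad 0\le t\le1,$$
where $M$ is a martingale with $M(1)=\omega$. Such paths are familiar from the method of random characteristics \cite{vSW}, and self-consistent equations were used for the Anderson model in \cite{BDH}. For $G_t=(H_0+V_t-z)^{-1}$, absorption gives $\|vG_tv\|\le C(1-t)^{-1}$ for \emph{every} profile. The drift of the flow is governed by $vG_tv\epsilon$, where the multiplication operator $\epsilon$ lies in some $\ell^s$. The bound $(1-t)^{-1}$ just fails to be integrable. Interpolation with a Hilbert--Schmidt bound improves it to
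$$\|vG_tv\epsilon\|_{\gS^s}\le C(1-t)^{-1+2/s},$$
and this lets us follow the resolvent up to $t=1$.

Absorption also explains the failure of (c). A strongly absorbing wall reflects a grazing wave almost without loss, so a tube with random walls can guide a wave to infinity. Additional scattering channels were found for deterministic anisotropic potentials by Yafaev \cite{Y}. Here the confinement is produced by a potential of mean zero.

The paper is arranged as follows.
\begin{itemize}
\item Section \ref{sec:interp} contains the interpolation estimate (Proposition \ref{prop:interp}).
\item In Section \ref{sec:res} we prove resolvent bounds for $p<2d$ (Theorem \ref{thm:res}).
\item In Section \ref{sec:ac} we deduce that the spectrum is purely absolutely continuous (Theorem \ref{thm:ac}).
\item In Section \ref{sec:wave} we prove a Cook criterion for random potentials and the existence of wave operators (Theorem \ref{thm:wave}).
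\item In Section \ref{sec:incomplete} we construct the guided waves (Theorem \ref{thm:incomplete}).
\end{itemize}

\section{Interpolation in Schatten spaces for absorbing potentials}\label{sec:interp}

We write $\|\cdot\|$ for the norm of $\ell^2(\Z^d)$ and for the operator norm, and $\gS^s$ for the Schatten classes. Functions on $\Z^d$ are identified with multiplication operators, and $z=E+i\eta$ with $\eta>0$. The following is the argument of \cite[Prop.~1]{FS}, with a weight on one side only.

\begin{proposition}\label{prop:interp}
Let $X$ be an operator on $\ell^2(\Z^d)$ with $\|X\|\le M_0$ and $\sup_x\|X\delta_x\|\le M_1$. Then, for $2\le s<\infty$ and $W\in\ell^s(\Z^d)$,
$$\|XW\|_{\gS^s}\le M_0^{1-2/s}M_1^{2/s}\|W\|_s .$$
\end{proposition}

\begin{proof}
By density and polar decomposition we may take $W\ge0$ finitely supported. Consider $S_\zeta=XW^{s\zeta/2}$ for $0\le\re\zeta\le1$, where the power is set to zero off the support of $W$. If $\re\zeta=0$, then $\|S_\zeta\|\le M_0$. If $\re\zeta=1$, then
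$$\|S_\zeta\|_{\gS^2}^2=\sum_xW_x^s\|X\delta_x\|^2\le M_1^2\|W\|_s^s .$$
Complex interpolation \cite[Thm.~2.9]{Si} at $\zeta=2/s$ gives the claim.
\end{proof}

\begin{lemma}\label{lem:abs}
Let $Q$ be a bounded real potential, $0\le v\le1$, $\im\gamma>0$, and $G=(H_0+Q-\gamma v^2-z)^{-1}$. Then
\begin{equation}\label{eq:ward}
\eta\|Gf\|^2\le|\langle f,Gf\rangle|,\qquad \|vGv\|\le\frac1{\im\gamma},\qquad \eta\|Gv\|^2\le\frac1{\im\gamma},
\end{equation}
and, for $2\le s<\infty$,
\begin{equation}\label{eq:schatten}
\|vGvW\|_{\gS^s}\le(\im\gamma)^{-1+2/s}\sup_x\|vG\delta_x\|^{2/s}\,\|W\|_s .
\end{equation}
\end{lemma}

\begin{proof}
The imaginary part of $\langle Gf,(H_0+Q-\gamma v^2-z)Gf\rangle$ gives
$$\eta\|Gf\|^2+\im\gamma\,\|vGf\|^2\le|\langle f,Gf\rangle| .$$
For $f=vh$ the right side is at most $\|h\|\,\|vGvh\|$. This proves \eqref{eq:ward}. Now apply Proposition \ref{prop:interp} to $X=vGv$.
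\end{proof}

\section{Resolvent bounds beyond the Stein--Tomas exponent}\label{sec:res}

\subsection{Statement of the bounds}

Since the spaces $\ell^p$ are nested, we assume from now on that $2<p<2d$. We fix an integer $m$ with
\begin{equation}\label{eq:m}
\frac1m<\frac2p-\frac1d .
\end{equation}
In particular $2m>p$. Almost surely $V\in\ell^p$, so $H$ is bounded and self-adjoint. We write $R=(H-z)^{-1}$.

\begin{theorem}[Uniform resolvent bounds]\label{thm:res}
Let $I\subset J$ be compact. There are $\delta_0,C>0$, depending only on $d,p,m,I$, with the following property. Let $\|v\|_p\le\delta_0$, $E\in I$ and $0<\eta\le1$. Then there is an event $\cG_z$ with
\begin{equation}\label{eq:bad}
\P(\cG_z^c)\le C\|v\|_p^{2m}
\end{equation}
such that, for all deterministic $h,\phi\in\ell^2$,
\begin{align}
\E\,\one_{\cG_z}\sum_{x,y}|R(x,y)-R_0(x,y)|^{4m}&\le C\|v\|_p^{2m},\label{eq:entries}\\
\E\,\one_{\cG_z}\big(\|vRvh\|^2+\eta\|Rvh\|^2\big)&\le C\|h\|^2,\label{eq:smooth}\\
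\E\,\one_{\cG_z}\,\eta\|RV\phi\|^2&\le C\|v\phi\|^2 .\label{eq:cook}
\end{align}
The events $\cG_z$ are defined on a fixed extension of the probability space and depend measurably on $z$.
\end{theorem}

In contrast to \eqref{eq:FS}, the bound \eqref{eq:smooth} is a bound on each vector separately. This is what allows it to hold for $p>d+1$.

\subsection{The free resolvent}

We put $g=R_0(0,0)$. The following facts are standard, and we include a proof for convenience.

\begin{lemma}\label{lem:free}
Let $I\subset J$ be compact. Uniformly for $E\in I$ and $0<\eta\le1$, we have $\im g\ge c>0$ and
$$|R_0(x,0)|\le C\langle x\rangle^{-(d-1)/2}\log(2+|x|).$$
\end{lemma}

\begin{proof}
We first check that $\{e=\lambda\}$ has nonzero Gauss curvature for $\lambda\in J$. By the symmetry $\xi\mapsto\xi+(\pi,\dots,\pi)$ we may take $\lambda<4$. With $c_j=\cos\xi_j$ and $s_j=\sin\xi_j$, we then have $\sum_j(1-c_j)<2$ and $s\ne0$. We claim that $\sum_jc_ju_j^2>0$ for $0\ne u\perp s$.

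This is clear unless some $c_j$, say $c_1$, is nonpositive. In that case $A=\sum_{j\ge2}(1-c_j)<1-|c_1|$. The function $F(a)=(1-a)^{-1}-(1-a)$ is convex, increasing and zero at $0$, so
$$|c_1|\sum_{j\ge2}s_j^2/c_j\le|c_1|F(A)<s_1^2 .$$
The claim follows from $s_1^2u_1^2\le(\sum_{j\ge2}s_j^2/c_j)(\sum_{j\ge2}c_ju_j^2)$.

Let $n(\lambda,x)=(2\pi)^{-d}\int_{e=\lambda}e^{ix\cdot\xi}|\nabla e|^{-1}d\sigma$. By stationary phase,
$$|\partial_\lambda^jn(\lambda,x)|\le C\langle x\rangle^{j-(d-1)/2},\qquad j=0,1,$$
locally uniformly in $J$. Take $\chi\in C_c^\infty(J)$ equal to one near $I$. Up to a rapidly decaying term, $R_0(x,0)=\int\chi(\lambda)n(\lambda,x)(\lambda-z)^{-1}d\lambda$. The integral of $\chi(\lambda)(\lambda-z)^{-1}$ is bounded, and
$$|n(\lambda,x)-n(E,x)|\le C\langle x\rangle^{-(d-1)/2}\min(1,\langle x\rangle|\lambda-E|).$$
This gives the upper bound. Finally, $\pi^{-1}\im g$ is the Poisson integral of $n(\cdot,0)\ge0$, which is bounded below near $I$.
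\end{proof}

Set $\kappa_x=\|vR_0\delta_x\|^2$, so that $\kappa=v^2*|R_0(\cdot,0)|^2$. Define $r$ by $1/r=1+1/m-2/p$. Then $r>d/(d-1)$ by \eqref{eq:m}, so $|R_0(\cdot,0)|^2$ is bounded in $\ell^r$. Young's inequality gives
\begin{equation}\label{eq:kappa}
\|\kappa\|_m\le C\|v\|_p^2 .
\end{equation}
This is the only place in this section where $p<2d$ is used.

\subsection{Proof of Theorem \ref{thm:res}}

\noindent\emph{Step 1. The flow.} We write $\omega_x=M_x(1)$, where the $M_x$ are independent martingales on $[0,1]$ with $M_x(0)=0$. In the Gaussian case $M_x$ is a Brownian motion, and we put $j_x=0$. In the Bernoulli case
$$M_x(t)=\sqrt t\,\varsigma_x(\log t),$$
where $\varsigma_x$ is the stationary Markov chain on $\{\pm1\}$ that flips at rate $1/4$. This is the parabolic martingale; see \cite{Em}. It makes jumps of size $j_x=-2M_x(t-)$ at rate $j_x^{-2}$, and between jumps it moves with velocity $-1/j_x$. In both cases $M_x(t)^2-t$ is a martingale and $|j_x|\le2$.

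Let $\sigma_x$ be predictable processes with values in a Hilbert space, with $\Sigma^2=\sum_x\|\sigma_x\|^2$ bounded. For $N_t=\sum_x\int_0^t\sigma_x\,dM_x$, $q\ge2$ and $t\le1$, we have the Burkholder-type inequality
\begin{equation}\label{eq:BDG}
\E\|N_t\|^q\le C_q\int_0^t\E\,\Sigma(t')^q\,dt' .
\end{equation}
Indeed, It\^o's and Taylor's formulas bound the derivative of the left side by $C\,\E(\|N\|^{q-2}\Sigma^2+\Sigma^q)$. One then applies the inequalities of Young and Gronwall.

We define
$$V_t=vM(t)-(1-t)gv^2,\qquad G_t=(H_0+V_t-z)^{-1}.$$
Then $G_1=R$, $\|G_t\|\le\eta^{-1}$ and $G_t(x,y)=G_t(y,x)$. For $t<1$, Lemma \ref{lem:abs} applies with $\gamma=(1-t)g$. Let $P_x$ be the projection onto $\delta_x$. We claim that
\begin{equation}\label{eq:sde}
dG=-\sum_xv_x\theta_x\,GP_xG\,dM_x+Gv^2\epsilon\,G\,dt,
\end{equation}
where
$$\theta_x=\frac1{1+v_xj_xG(x,x)},\qquad\epsilon_x=\theta_xG(x,x)-g,$$
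and all coefficients are evaluated at $t-$.

Suppose first that $v$ is finitely supported. In the Gaussian case \eqref{eq:sde} is It\^o's formula. In the Bernoulli case, a jump at $x$ changes $G$ by $-v_xj_x\theta_xGP_xG$. Between jumps, $G'=\sum_xv_xj_x^{-1}GP_xG-gGv^2G$. Since $1-\theta_x=v_xj_x\theta_xG(x,x)$, we again obtain \eqref{eq:sde}.

For general $v$ we truncate and pass to the limit, after applying both sides to a vector. This is justified by dominated convergence. Indeed, the truncated resolvents converge in norm, uniformly in $t$. Moreover $|\theta_x|\le1+2/\eta$, because $\theta_x=1-v_xj_x\widetilde G(x,x)$ with $\widetilde G$ the resolvent after the jump.

\medskip
\noindent\emph{Step 2. Stopping.} Put
$$K_x=\|vG_t\delta_x\|^2,\qquad D=G_t-R_0,\qquad\Phi_t=\sum_xK_x^m+\sum_{x,y}|D(x,y)|^{4m}.$$
Almost surely $V_t$ is right-continuous with left limits in $\ell^p$. Hence so are $vG_t$ and $D=-G_tV_tR_0$ in $\gS^p$. Since $\sum_x\|A\delta_x\|^q\le\|A\|_{\gS^q}^q$ for $q\ge2$, the process $\Phi_t$ is finite and right-continuous. Let
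$$\tau=\min\big(1,\inf\{t:\Phi_t>1\}\big),\qquad\cG_z=\Big\{\sup_{t\le1}\Phi_t\le1\Big\}.$$
On $\cG_z$ we have $G_\tau=R$, and on its complement $\Phi_\tau\ge1$.

For $t<\tau$ we have $K_x\le1$ and $|G_t(x,y)|\le C$. If $\delta_0$ is small, then also $|\theta_x|\le2$ and $|\epsilon_x|\le|D(x,x)|+Cv_x$. Therefore $\|\epsilon\|_{4m}\le C$, and \eqref{eq:schatten} gives the central estimate
\begin{equation}\label{eq:drift}
\|vG_tv\epsilon\|_{\gS^{4m}}\le C(1-t)^{-1+\frac1{2m}},\qquad t<\tau .
\end{equation}

\medskip
\noindent\emph{Step 3. Propagation of weighted norms.} Let $f\in\ell^2$ be deterministic and $Y=vG_tf$. By \eqref{eq:sde},
$$dY=-\sum_x\theta_xY(x)\,vG\delta_x\,dM_x+vGv\epsilon\,Y\,dt .$$
For $t<\tau$ the martingale part has $\Sigma^2\le4\sum_x|Y(x)|^2K_x\le4\|Y\|^2$. We use \eqref{eq:BDG} for this part. For the drift we use \eqref{eq:drift} and H\"older's inequality. For $q=2$ and $q=2m$ this gives
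$$\E\|Y_{t\wedge\tau}\|^q\le C\|Y_0\|^q+C\int_0^t(1-t')^{-1+\frac1{2m}}\,\E\|Y_{t'\wedge\tau}\|^q\,dt' .$$
The kernel is integrable on $[0,1]$. Gronwall's inequality therefore yields
\begin{equation}\label{eq:prop}
\sup_{t\le1}\E\|vG_{t\wedge\tau}f\|^q\le C\|vG_0f\|^q .
\end{equation}

\medskip
\noindent\emph{Step 4. The probability of stopping.} At $t=0$ we have $G_0=R_0+gG_0v^2R_0$, and $\|vG_0v\|\le C$ by \eqref{eq:ward}. Hence, at $t=0$,
$$K_x\le C\kappa_x,\qquad|D(x,y)|\le C(\kappa_x\kappa_y)^{1/2}.$$
By \eqref{eq:kappa}, $\Phi_0\le C\|v\|_p^{2m}$. Summing \eqref{eq:prop} with $q=2m$ over $f=\delta_x$ gives
\begin{equation}\label{eq:K}
\sup_{t\le1}\E\sum_xK_x(t\wedge\tau)^m\le C\|v\|_p^{2m}.
\end{equation}

Next consider the $(x,y)$ entry of \eqref{eq:sde} for $t<\tau$. Its martingale part satisfies
$$\Sigma^2\le4\sum_nv_n^2|G(x,n)|^2|G(n,y)|^2\le C\min(K_x,K_y)\le C(K_xK_y)^{1/2}.$$
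Its drift is at most $C(K_xK_y)^{1/2}\le C(K_xK_y)^{1/4}$. By \eqref{eq:BDG},
$$\E|D_\tau(x,y)|^{4m}\le C|D_0(x,y)|^{4m}+C\,\E\int_0^\tau(K_xK_y)^m\,dt .$$
We sum over $x$ and $y$, and use \eqref{eq:K} together with $\sum_yK_y^m\le1$ for $t<\tau$. We obtain $\E\Phi_\tau\le C\|v\|_p^{2m}$, which proves \eqref{eq:bad} and \eqref{eq:entries}.

\medskip
\noindent\emph{Step 5. Unweighted norms.} By \eqref{eq:sde},
$$d(Gf)=-\sum_x\theta_xY(x)\,G\delta_x\,dM_x+Gv\epsilon\,Y\,dt .$$
For $t<\tau$, \eqref{eq:ward} gives $\eta\|G\delta_x\|^2\le C$ and $\eta^{1/2}\|Gv\|\le C(1-t)^{-1/2}$. It follows from \eqref{eq:BDG} and \eqref{eq:prop} that
\begin{equation}\label{eq:compare}
\E\,\eta\|(G_\tau-G_0)f\|^2\le C\|vG_0f\|^2 .
\end{equation}
Taking $f=vh$ in \eqref{eq:prop} and \eqref{eq:compare}, and using \eqref{eq:ward} at $t=0$, we obtain \eqref{eq:smooth}.

Finally let $f=(H_0-z)\phi$. Then $RV\phi=\phi-Rf$ and $G_0f=\phi+gG_0v^2\phi$. By \eqref{eq:ward},
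$$\|vG_0f\|^2+\eta\|G_0f-\phi\|^2\le C\|v\phi\|^2 .$$
Together with \eqref{eq:compare}, this proves \eqref{eq:cook}. \qed

\section{Application of the resolvent bounds: absolutely continuous spectrum}\label{sec:ac}

We remove the smallness assumption by finite rank perturbations. Here and below, $H^N$ denotes the operator \eqref{eq:H} with profile $v^N=v\one_{|x|>N}$, and $R^N$ is its resolvent. Note that $\|v^N\|_p\to0$.

\begin{theorem}[Purely absolutely continuous spectrum]\label{thm:ac}
Let $d\ge2$, let $v\in\ell^p(\Z^d)$ with $p<2d$, and let the $\omega_x$ be Gaussian. Then almost surely $H$ has no singular spectrum in $J$.
\end{theorem}

The passage from positivity of boundary values to the absence of singular spectrum follows Simon and Wolff \cite{SW} and Jak\v si\'c and Last \cite{JL}.

\begin{proof}
Fix a compact $I\subset J$ and a site $x$ with $v_x\neq0$. By Fubini's theorem, for almost every $E\in I$ all entries of all $R^N(E+i0)$ exist and are finite almost surely. Fix such an $E$. By \eqref{eq:bad}, \eqref{eq:entries}, Lemma \ref{lem:free} and Fatou's lemma, the event
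$$\im R^N(E+i0)(x,x)>0$$
has probability at least $1-C\|v^N\|_p^{2m}$ for large $N$.

We condition on $(\omega_y)_{|y|>N}$ in this event, with $N\ge|x|$. Let $\Lambda=\{|y|\le N:v_y\ne0\}$, and let $Q$ be the restriction of $R^N(E+i0)$ to $\Lambda$. Whenever $\det(1+QV_\Lambda)\ne0$, the restriction of $R(E+i0)$ to $\Lambda$ exists and equals $(1+QV_\Lambda)^{-1}Q$. The expression
$$|\det(1+QV_\Lambda)|^2\,\im\big[(1+QV_\Lambda)^{-1}Q\big](x,x)$$
is a polynomial in $V_\Lambda\in\R^\Lambda$ which does not vanish at $0$. Since $V_\Lambda$ has a density, the determinant and this polynomial are almost surely nonzero. Letting $N\to\infty$, we conclude that $R(E+i0)(x,x)$ almost surely exists and lies in the open upper half-plane.

Let $\mathcal N\subset I$ be the set of energies where this fails. By Fubini's theorem, $\mathcal N$ is almost surely a Lebesgue null set. It does not depend on $\omega_x$, because $R(x,x)^{-1}-V(x)$ does not. In $I$, the singular part of the spectral measure $\mu_x$ of $\delta_x$ is carried by $\mathcal N$. The spectral averaging formula \cite{SW} states that $\int_\R\mu_x(\mathcal N)\,dV(x)=|\mathcal N|$. Hence $\mu_x$ is almost surely absolutely continuous on $I$.

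It remains to consider the orthogonal complement of the cyclic subspaces of all $\delta_x$ with $v_x\ne0$. There $H$ coincides with $H_0$, whose spectrum is absolutely continuous.
\end{proof}

\section{Application of the resolvent bounds: existence of wave operators}\label{sec:wave}

\begin{theorem}[Wave operators]\label{thm:wave}
Let $d\ge2$, let $v\in\ell^p(\Z^d)$ with $p<2d$, and let the $\omega_x$ be Gaussian or Bernoulli. Then almost surely the wave operators $W_\pm$ exist. In particular, $J$ is contained in the absolutely continuous spectrum of $H$.
\end{theorem}

Cook's method requires $\|Ve^{-itH_0}f\|$ to be integrable in time. We show that for random potentials a little more than square integrability suffices. We allow approximate solutions of the free equation, since they are needed in Section \ref{sec:incomplete}. Let $\cH_I(H)$ denote the absolutely continuous subspace of $H$ associated with $I$.

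\begin{proposition}[Cook criterion for random potentials]\label{prop:cook}
Let $v$ be as in Theorem \ref{thm:wave} and let $I\subset J$ be compact. Let $u\in C^1([0,\infty),\ell^2)$ be bounded and deterministic, and set $\tilde u(z)=i\int_0^\infty e^{izt}u(t)\,dt$. Assume the following.
\begin{enumerate}
\item[(A)] $\eta\|\tilde u(z)\|^2$ is bounded for $E\in I$ and $0<\eta\le1$, and $\eta\int_{\R\setminus I}\|\tilde u(z)\|^2dE\to0$ as $\eta\to0$.
\item[(B)] For $t\ge1$ we have $(i\partial_t-H_0)u=va+b$. Here, for some $c,\nu>0$, the function $a(t)$ is supported in $\{|x|\ge ct\}$, and
$$\|vu(t)\|+\|a(t)\|=O(t^{-1/2-\nu}),\qquad\|b(t)\|=O(t^{-1-\nu}).$$
\end{enumerate}
Then almost surely $\Omega(t)=e^{itH}u(t)$ converges as $t\to\infty$, and the limit lies in $\cH_I(H)$.
\end{proposition}

\begin{proof}
We may assume $\|u(t)\|\le1$. By (B) the derivative of $\|u(t)\|^2$ is integrable, so $\|u(t)\|$ has a limit $L$. Almost surely $\Omega'(t)\to0$, since $V$ vanishes at infinity and $\|vu(t)\|\to0$. It therefore suffices to consider integer times.

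\medskip
\noindent\emph{Step 1. Reduction to small profiles.} We must show that
$$\delta(H):=\inf_{\Psi\in\cH_I(H)}\limsup_{t\to\infty}\|u(t)-e^{-itH}\Psi\|$$
vanishes almost surely. The difference $H-H^N$ has finite rank. By the Kato--Rosenblum theorem \cite[Thm.~XI.8]{RS3}, $e^{itH}e^{-itH^N}\Psi$ converges to an element of $\cH_I(H)$ for every $\Psi\in\cH_I(H^N)$. Hence $\delta(H)\le\delta(H^N)$.

Because of the support condition on $a$, the hypotheses also hold for $v^N$. It is therefore enough to prove, for $\|v\|_p\le\delta_0$, that
\begin{equation}\label{eq:goal}
\E\,\delta(H)^2\le C\|v\|_p^m,
\end{equation}
with $C$ independent of the constants in (A) and (B).

\medskip
\noindent\emph{Step 2. Laplace transform.} For fixed $\eta$, let $\|\cdot\|_*$ be the norm of $L^2(\R,\pi^{-1}\eta\,dE;\ell^2)$. By Plancherel's theorem,
$$\Big\|\int_0^\infty e^{izt}F(t)\,dt\Big\|_*^2=2\eta\int_0^\infty e^{-2\eta t}\|F(t)\|^2dt .$$
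In particular $\|R\Psi\|_*=\|\Psi\|$ for $\Psi\in\ell^2$. Also $\|\tilde u\|_*\le1$, and $\|\tilde u\|_*\to L$ as $\eta\to0$.

For $s\ge1$, let $\tilde u_s$, $\tilde a_s$, $\tilde b_s$ be the integrals $i\int_s^\infty e^{izt}(\cdot)\,dt$ of $u$, $a$, $b$. Integration by parts gives
$$(H_0-z)\tilde u_s=e^{izs}u(s)-v\tilde a_s-\tilde b_s .$$
We split the integral in
$$R\Omega(s)-\tilde u=i\int_0^\infty e^{izt}\big(e^{-i(t-s)H}u(s)-u(t)\big)\,dt$$
at $t=s$. The part with $t\ge s$ equals $e^{izs}Ru(s)-\tilde u_s=Z_s+R\tilde b_s$, where
$$Z_s=Rv\tilde a_s-RV\tilde u_s .$$
By Minkowski's inequality, $\|R\tilde b_s\|_*\le\int_s^\infty\|b\|\,dt$. Therefore
\begin{equation}\label{eq:split}
\|R\Omega(s)-\tilde u-Z_s\|_*\le2\sqrt{2\eta s}+\int_s^\infty\|b(t)\|\,dt .
\end{equation}

\medskip
\noindent\emph{Step 3. A maximal estimate.} Let $P$ be the indicator function of the random set of those $E\in I$ for which $\cG_{E+i\eta}$ occurs. Put $Z_\infty=0$. By \eqref{eq:smooth}, \eqref{eq:cook} and Plancherel's theorem,
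$$\E\|P(Z_s-Z_{s'})\|_*^2\le C\int_s^{s'}\big(\|a\|^2+\|vu\|^2\big)\,dt,\qquad1\le s<s'\le\infty .$$
We now use the bisection argument of Rademacher and Menshov. For an integer $s\in[2^k,2^{k+1}]$, the difference $Z_s-Z_{2^{k+1}}$ is a sum of increments over at most $k+1$ dyadic intervals of different lengths. The Schwarz inequality and (B) then give
$$\E\max_{2^k\le s\le2^{k+1}}\|PZ_s\|_*^2=O\big((k+1)^22^{-2\nu k}\big).$$
Consequently, uniformly in $\eta$,
\begin{equation}\label{eq:max}
\E\sup_{s\ge S}\|PZ_s\|_*^2\to0\qquad\text{as }S\to\infty .
\end{equation}
Since $\tilde u$ is deterministic, \eqref{eq:bad} and (A) also give
\begin{equation}\label{eq:rest}
\limsup_{\eta\to0}\E\|(1-P)\tilde u\|_*^2\le C\|v\|_p^{2m}.
\end{equation}

\medskip
\noindent\emph{Step 4. Conclusion.} We let $\eta\to0$ along a fixed sequence and define
$$q(S,S')=\liminf_{\eta\to0}\max_{S\le s\le S'}\|R\Omega(s)-\tilde u\|_* .$$
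Expanding the square, we find
\begin{align*}
\|R\Omega(s)-\tilde u\|_*^2&=\|u(s)\|^2-\|\tilde u\|_*^2-2\re\langle\tilde u,R\Omega(s)-\tilde u\rangle_*\\
&\le\|u(s)\|^2-\|\tilde u\|_*^2+2\|P(R\Omega(s)-\tilde u)\|_*+4\|(1-P)\tilde u\|_* .
\end{align*}
We insert \eqref{eq:split}, \eqref{eq:max} and \eqref{eq:rest}, and use Fatou's lemma and monotone convergence. This gives
\begin{equation}\label{eq:q}
\limsup_{S\to\infty}\E\sup_{S'}q(S,S')^2\le C\|v\|_p^m .
\end{equation}

Since $\Psi\mapsto R\Psi$ is an isometry, $\|\Omega(s)-\Omega(S)\|\le2q(S,S')$ for $S\le s\le S'$. Let $\Psi'$ be the component of $\Omega(S)$ orthogonal to $\cH_I(H)$. The function $\pi^{-1}\eta\|R\Psi'\|^2$ is the Poisson integral of a measure with no absolutely continuous part in $I$. Hence $\eta^{1/2}\|R\Psi'\|$ tends to zero almost everywhere on $I$. It is bounded in $L^2(dE)$, so it tends to zero in $L^1(I)$. By (A), $\langle R\Psi',\tilde u\rangle_*\to0$. Since $\|\Psi'\|^2=\langle R\Psi',R\Omega(S)\rangle_*$, we obtain $\|\Psi'\|\le q(S,S')$.

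Thus $\delta(H)\le3\sup_{S'}q(S,S')$ for every $S$, and \eqref{eq:goal} follows from \eqref{eq:q}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wave}]
Let $\hat f$ be smooth and compactly supported in $\{e\in J,\ \prod_j\cos\xi_j\ne0\}$, and let $u(t)=e^{-itH_0}f$. The spectral measure of $f$ has a bounded density, supported in the interior of some compact $I\subset J$. This gives (A). The Hessian of $e$ is nondegenerate on the support of $\hat f$, so
\begin{equation}\label{eq:disp}
\|e^{-itH_0}f\|_\infty\le C|t|^{-d/2}.
\end{equation}
By H\"older's inequality,
$$\|vu\|\le\|v\|_p\|u\|_2^{1-2/p}\|u\|_\infty^{2/p}\le Ct^{-d/p}.$$
Since $d/p>1/2$, condition (B) holds with $a=b=0$. Countably many such $f$ are dense in $\Ran\one_J(H_0)$, so $W_+$ exists almost surely. Complex conjugation gives $W_-$.
\end{proof}

\begin{remark}
The profile $v_x=(\langle x\rangle\log(2+|x|))^{-1/2}$ lies in $\ell^{2d}$, and for it $\int_0^\infty\|ve^{-itH_0}f\|^2dt$ diverges. This suggests that the wave operators need not exist when $p=2d$, but we do not prove it.
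\end{remark}

\section{Optimality of the Stein--Tomas exponent for completeness}\label{sec:incomplete}

\begin{theorem}[Failure of asymptotic completeness]\label{thm:incomplete}
Let $d\ge2$ and $d+1<p<2d$, and let the $\omega_x$ be Gaussian or Bernoulli. There is $v\in\ell^p(\Z^d)$ such that almost surely $\Ran W_\pm\ne\cH_J(H)$. The same holds for every positive multiple of $v$.
\end{theorem}

\begin{proof}
\emph{Step 1. The tube.} Since $p>d+1$, we can choose $\beta\in(1/3,1/2)$ and $\alpha>0$, both close to $1/2$, such that
\begin{equation}\label{eq:exponents}
\alpha<3\beta-1,\qquad(p-1)\alpha>1+(d-2)\beta .
\end{equation}
Then $\alpha<\beta$. We write $x=(r,y)\in\Z\times\Z^{d-1}$ and put $w=r^\beta$ and $h=r^\alpha$. For a large integer $r_0$ we define
$$\cW=\big\{r\ge r_0,\ \big||y|-w\big|\le2h\big\},\qquad v=h^{-1}\one_{\cW}.$$
For each $r$, the wall $\cW$ contains $O(w^{d-2}h)$ sites. Hence $v\in\ell^p$ by \eqref{eq:exponents}. Positive multiples of $v$ only change the constants below.

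\medskip
\noindent\emph{Step 2. An approximate guided wave.} Let $U$ be a nonzero radial solution of $-\Delta U=\Lambda U$ on $\R^{d-1}$, with $\Lambda>0$ chosen so that $U$ vanishes on the unit sphere. For $d=2$ one can take $U(y)=\cos(\pi y/2)$. For $E\in[1/2,3/2]$ we put $k=\arccos(1-E/2)$, $\mu=2\sin k$, and
$$\Theta=kr-\frac{\Lambda r^{1-2\beta}}{(1-2\beta)\mu},\qquad
\varphi_E(r,y)=w^{-\frac{d-1}2}\,U\Big(\frac yw\Big)\exp\Big(i\Theta+i\frac{\mu\beta|y|^2}{4r}\Big).$$
Regard $B=e^{-ikr}\varphi_E$ as a function of real variables. A direct computation gives
$$(i\mu\partial_r+\Delta_y)B=\frac{\mu^2\beta(1-\beta)|y|^2}{4r^2}B .$$
For $|y|\le3w$ we have $|\partial_r^j\partial_y^\gamma B|\le Cw^{-\frac{d-1}2-2j-|\gamma|}$, because $w^2\le r$. Taylor's formula therefore yields, for $|y|\le2w$,
$$|(H_0-E)\varphi_E|\le Cw^{-\frac{d-1}2}\big(r^{2\beta-2}+r^{-4\beta}\big)\le Cw^{-\frac{d-1}2}r^{-1-\nu}.$$
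Here $\nu>0$ is small, and we choose it so that also $2\nu\le3\beta-\alpha-1$.

Let $\vartheta$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
$$\chi=\vartheta\big((|y|-w)/h\big)\one_{r\ge r_0},\qquad\psi_E=\chi\varphi_E .$$
For $r>r_0$ the function $[H_0,\chi]\varphi_E$ is supported in $\cW$. Since $U$ vanishes on the unit sphere, on $\cW$ and its neighbouring sites we have
$$|\varphi_E|\le Chw^{-\frac{d+1}2},\qquad|\nabla_y\varphi_E|\le Cw^{-\frac{d+1}2}.$$
Moreover $|\nabla_y^j\chi|\le Ch^{-j}$ for $j=1,2$, and $|\partial_r\chi|\le Cw/(rh)\le Ch^{-2}$. It follows that $|[H_0,\chi]\varphi_E|\le Ch^{-1}w^{-\frac{d+1}2}$.

We can thus write $(H_0-E)\psi_E=va_E+b_E$, where $va_E$ is the commutator term for $r>r_0$ and $b_E$ is the rest. All terms are supported in $\{r\ge r_0-1,\ |y|\le2w\}$, and
\begin{equation}\label{eq:majorants}
|\psi_E|\le Cw^{-\frac{d-1}2},\qquad|v\psi_E|+|a_E|\le Cw^{-\frac{d+1}2}\one_{\cW},\qquad|b_E|\le Cw^{-\frac{d-1}2}r^{-1-\nu}.
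\end{equation}
For fixed $r$, the sums over $y$ of the squares of these three majorants are, respectively,
\begin{equation}\label{eq:slices}
O(1),\qquad O(hw^{-3})=O(r^{-1-2\nu}),\qquad O(r^{-2-2\nu}).
\end{equation}

\medskip
\noindent\emph{Step 3. Superposition.} Let $F_E$ be one of $\psi_E$, $v\psi_E$, $a_E$, $b_E$, and let $\mathcal B(x)$ be its majorant in \eqref{eq:majorants}. The quantities $|y|^2/r$ and $\Theta(r+\sigma)-\Theta(r)$, for $|\sigma|\le1$, stay bounded when $E$ varies in a small complex neighbourhood of $[1/2,3/2]$. The estimates of Step 2 therefore hold there for $e^{-i\Theta}F_E$. By Cauchy's formula, every $E$-derivative of $e^{-i\Theta}F_E$ is $O(\mathcal B)$ on $[1/2,3/2]$.

We have $\partial_E\Theta=r/\mu+O(r^{1-2\beta})$ and $1.3<\mu<1.95$. For $r_0$ large this gives $r/2\le\partial_E\Theta\le r$. Likewise $|\partial_E^2\Theta|\ge cr$, and all $E$-derivatives of $\Theta$ are $O(r)$. Fix $0\ne\rho\in C_c^\infty((1/2,3/2))$. Van der Corput's lemma and integration by parts give, for every $n$,
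\begin{equation}\label{eq:osc}
\Big|\int e^{-iEt}\rho(E)F_E(x)\,dE\Big|\le C_n\mathcal B(x)\times
\begin{cases}t^{-1/2}&\text{if }t/2\le r\le3t,\\(r+|t|)^{-n}&\text{otherwise.}\end{cases}
\end{equation}

We define
$$u(t)=\int e^{-iEt}\rho(E)\psi_E\,dE .$$
By \eqref{eq:slices} and \eqref{eq:osc}, $u$ is bounded and $C^1$ in $\ell^2$ and satisfies (B). For the support condition, we move the contribution of $a_E$ from the region $r<t/2$ into $b$.

To verify (A) with $I=[1/4,7/4]$, we write $\tilde u(z)=\int\rho(\lambda)\psi_\lambda(\lambda-z)^{-1}d\lambda$ and estimate its $\ell^2$ norm in $y$ for fixed $r$.
\begin{itemize}
\item If $E\notin I$, one integration by parts gives the bound $C/(r\langle E\rangle)$.
\item If $E\in I$, one integration by parts gives the bound $C/(\eta r)$.
\item If $E\in I$, we also have the bound $C$. Indeed, for $|\lambda-E|>1/r$ we integrate by parts. For $|\lambda-E|\le1/r$ we subtract the value of $\rho\psi$ at $E$ and use that its Lipschitz constant is $O(r)$.
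\end{itemize}
Squaring and summing over $r$ proves (A).

\medskip
\noindent\emph{Step 4. The new channel.} By Proposition \ref{prop:cook}, almost surely
$$\Psi=\lim_{t\to\infty}e^{itH}u(t)$$
exists and lies in $\cH_J(H)$. We claim that $\Psi\ne0$. By Plancherel's theorem, for $r\ge r_0$,
$$\int_\R\sum_y|u(t,r,y)|^2dt=2\pi\int|\rho(E)|^2\sum_y|\psi_E(r,y)|^2dE\ge c>0 .$$
We sum this over $T\le r\le2T$. By \eqref{eq:osc}, the times outside $[T/3,4T]$ contribute $O(1)$. Hence $\int_{T/3}^{4T}\|u(t)\|^2dt\ge cT-C$, and so $\|\Psi\|=\lim\|u(t)\|>0$.

Finally, let $f$ be as in the proof of Theorem \ref{thm:wave}. By \eqref{eq:disp} and \eqref{eq:osc},
$$|\langle e^{-itH_0}f,u(t)\rangle|\le Ct^{-d/2}\|u(t)\|_1\le Ct^{-\frac{(d-1)(1-\beta)}2}\longrightarrow0 .$$
Therefore $\Psi$ is orthogonal to $\Ran W_+$. Its complex conjugate lies in $\cH_J(H)$ and is orthogonal to $\Ran W_-$.
\end{proof}

\begin{thebibliography}{99}

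\bibitem{BDH} A. Black, R. Drogin, and F. Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, arXiv:2506.06468.

\bibitem{B02} J. Bourgain, \emph{On random Schr\"odinger operators on $\Z^2$}, Discrete Contin. Dyn. Syst. 8 (2002), 1--15.

\bibitem{B03} J. Bourgain, \emph{Random lattice Schr\"odinger operators with decaying potential: some higher dimensional phenomena}, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 1807, Springer, 2003, 70--98.

\bibitem{CM} J.-C. Cuenin and K. Merz, \emph{Random Schr\"odinger operators with complex decaying potentials}, arXiv:2201.04466.

\bibitem{D} S. A. Denisov, \emph{Absolutely continuous spectrum of multidimensional Schr\"odinger operator}, Int. Math. Res. Not. (2004), 3963--3982.

\bibitem{Em} M. \'Emery, \emph{On the Az\'ema martingales}, in S\'eminaire de Probabilit\'es XXIII, Lecture Notes in Math. 1372, Springer, 1989, 66--87.

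\bibitem{FS} R. L. Frank and J. Sabin, \emph{Restriction theorems for orthonormal functions, Strichartz inequalities, and uniform Sobolev estimates}, Amer. J. Math. 139 (2017), 1649--1691.

\bibitem{IS} A. D. Ionescu and W. Schlag, \emph{Agmon--Kato--Kuroda theorems for a large class of perturbations}, Duke Math. J. 131 (2006), 397--440.

\bibitem{JL} V. Jak\v si\'c and Y. Last, \emph{Spectral structure of Anderson type Hamiltonians}, Invent. Math. 141 (2000), 561--577.

\bibitem{OAI} OpenAI, \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint, 2026, github.com/openai/math.

\bibitem{RS3} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics III: Scattering Theory}, Academic Press, 1979.

\bibitem{RS} I. Rodnianski and W. Schlag, \emph{Classical and quantum scattering for a class of long range random potentials}, Int. Math. Res. Not. (2003), 243--300.

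\bibitem{Si} B. Simon, \emph{Trace Ideals and Their Applications}, Cambridge University Press, 1979.

\bibitem{SW} B. Simon and T. Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. 39 (1986), 75--90.

\bibitem{vSW} P. von Soosten and S. Warzel, \emph{Random characteristics for Wigner matrices}, Electron. Commun. Probab. 24 (2019).

\bibitem{Y} D. R. Yafaev, \emph{On the break-down of completeness of wave operators in potential scattering}, Comm. Math. Phys. 65 (1979), 167--179.

\end{thebibliography}

\end{document}
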